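\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\CC}{\mathcal C}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\VV}{\mathcal V}
\newcommand{\xx}{\mathbf x}
\newcommand{\uu}{\mathbf u}
\newcommand{\ww}{\mathbf w}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Adelic rigidity and badly approximable points]{Adelic rigidity in positive characteristic and multiples of badly approximable points}
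\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a global field of positive characteristic. We show that Haar measure is the only probability measure on $\PGL_2(F)\backslash\PGL_2(\A)$ invariant under the adelic diagonal group. This is the function field counterpart of a theorem of E.~Lindenstrauss ('06). Invariance at somewhat more than half of the places is enough, and one half is the exact threshold. The proof counts lattice points and makes no use of entropy. By a related count we show that every real vector, and every vector of Laurent series over a finite field, has multiples with arbitrarily small Lagrange constant, with an explicit bound on the multiplier.
\end{abstract}
\maketitle

\section{Introduction}
\noindent Fix a global field $F$, with ring of adeles $\A$, and write
\[
G=\PGL_2,\qquad X=G(F)\backslash G(\A),\qquad a(y)=\begin{bmatrix}y&0\\0&1\end{bmatrix}.
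\]
The space $X$ carries a unique probability measure invariant under right multiplication by $G(\A)$, called \emph{Haar measure}. One may ask whether invariance under the diagonal group $a(\A^\times)$ already characterizes it. E.~Lindenstrauss \cite[Theorem 1.4]{Lin} proved this unique ergodicity statement for $\SL_2$ over $\Q$. M.~Einsiedler and Lindenstrauss \cite[Theorems 1.6 and 1.7]{EL} extended it to number fields and to smaller acting groups. These theorems stand out among rigidity results for diagonal actions in that they have no entropy hypothesis.

They also have a Diophantine side. Let $(R,\KK)$ be either $(\Z,\R)$ or $(\F_q[t],\F_q(\!(1/t)\!))$, with $|t|=q$ in the second case. Let $\NN\subset R$ be the set of positive integers or of monic polynomials, respectively. The \emph{Lagrange constant} of a point $\xx\in\KK^d$ is
\[
L(\xx)=\liminf_{n\in R,\ |n|\to\infty}|n|^{1/d}\dist(n\xx,R^d),
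\]
where distances are measured in the max norm $\|\cdot\|$, and $\xx$ is \emph{badly approximable} if $L(\xx)>0$. M.~Boshernitzan conjectured that
\begin{equation}\label{bosh}
\inf_{k\in\NN}L(k\xx)=0
\end{equation}
for every real number $\xx$. Einsiedler, L.~Fishman, and U.~Shapira \cite[Theorem 1.11]{EFS} deduced this from Lindenstrauss's theorem, and a version which is uniform in $\xx$ is proved in \cite[Theorem 1.8]{EL}. Both results concern $d=1$ and $\KK=\R$, and neither comes with a rate. In higher dimensions, Y.~Bugeaud \cite{Bug} proved a sharp form of \eqref{bosh} for certain algebraic points. These works leave the following open.

\begin{question}\label{question}
Is the adelic diagonal action uniquely ergodic when $F$ has positive characteristic? Does \eqref{bosh} hold for every $\xx$ in every dimension, over $\R$ and over $\F_q(\!(1/t)\!)$, and can it be made effective?
\end{question}

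The first part is not a formal consequence of the known arguments, since rigidity often fails in positive characteristic. The $t$-adic Littlewood conjecture is false in every odd characteristic \cite{ANL,LS}, and the full diagonal group can have bounded orbits which are not closed \cite{HS}. The closest positive results are the measure classification theorems of Einsiedler, Lindenstrauss, and A.~Mohammadi \cite{ELM}. These concern simple groups of higher rank, and they say nothing about measures of zero entropy.

In this paper we answer both parts of Question \ref{question} affirmatively.

\subsection{Main results}
Let $F$ be a global function field. Call a set $\VV$ of places of $F$ \emph{large} if there exists $\theta>1/2$ such that, in every divisor class of sufficiently large degree, the proportion of places which belong to $\VV$ is at least $\theta$. Every cofinite set of places is large. For $F=\F_q(t)$, the condition asks for a proportion $\theta$ of the monic irreducible polynomials of each sufficiently large degree.

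\begin{theorem}\label{theoremrigid}
Let $F$ be a global function field of any characteristic, and let $\VV$ be a large set of places. Let $\mu$ be a Borel probability measure on $X$ which is invariant under $a(F_v^\times)$ for every $v\in\VV$. Then $\mu$ is Haar measure. In particular, the action of $a(\A^\times)$ on $X$ is uniquely ergodic.
\end{theorem}

Two examples show the limits of this theorem. First, let $E/F$ be a separable quadratic extension which is ramified at some place. The places which split in $E$ make up a proportion $1/2+o(1)$ of each divisor class. The torus $E^\times/F^\times$ has a compact adelic orbit in $X$, and a translate of this orbit carries a probability measure invariant under $a(F_v^\times)$ for all split $v$. So the constant $1/2$ cannot be lowered.

Second, in characteristic zero one may replace the acting group by its subgroup of $n$th powers, for any $n$ (see \cite{EL}). In characteristic $p$ this is false for $n=p$. Indeed, the subfield $F^p$ gives a finite volume orbit of $G(\A^p)$, whose invariant measure is singular with respect to Haar measure and is preserved by $a(y^p)$ for all $y\in\A^\times$.

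Our second theorem covers both choices of $(R,\KK)$. For $P\geq 2$ let
\[
D_P=\prod_{|\ell|\leq P}\ell^{\,r},\qquad r=\lceil P\log^2P\rceil,
\]
where $\ell$ runs over the primes in $\NN$.

\begin{theorem}\label{theoremmultiples}
For each $d\geq1$ there is an effectively computable constant $C=C(d,R)$ with the following property. For all $\xx\in\KK^d$ and all $P\geq C$, some divisor $k\in\NN$ of $D_P$ satisfies
\begin{equation}\label{smooth}
L(k\xx)^d\leq C\,\frac{\log P}{P^{1/d}}\cdot
\end{equation}
Moreover, for all $\xx\in\KK^d$ and all $M\geq C$,
\begin{equation}\label{rate}
\min_{k\in\NN,\ |k|\leq M}L(k\xx)\leq C\,\frac{(\log\log M)^2}{(\log M)^{1/(2d^2)}}\cdot
\end{equation}
\end{theorem}

This goes beyond \cite[Theorem 1.11]{EFS} in the following respects:
\begin{itemize}
\item It holds in positive characteristic as well as over the reals.
\item It holds for every $d$. For $d\geq2$ the relevant acting group is the non-maximal torus $\{\operatorname{diag}(y,1,\ldots,1)\}$ in $\PGL_{d+1}$, to which the theorems of \cite{Lin,EL} do not apply.
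\item It bounds both the size and the prime factors of the multiplier. To obtain $L(k\xx)\leq\epsilon$, only primes of size polynomial in $1/\epsilon$ are needed.
\end{itemize}
We do not expect the rate in \eqref{rate} to be optimal. The two theorems are proved independently, and Section \ref{sectionmultiples} can be read on its own.

\section{Heights}\label{sectionheights}

In this section and the next, $F$ is a global function field of characteristic $p$ with field of constants $\F_q$. For each place $v$, let $\OO_v\subset F_v$ be the ring of integers and let $\varpi_v$ be a uniformizer. Put $q_v=q^{\deg v}=|\varpi_v|_v^{-1}$, $K_v=G(\OO_v)$, and $K=\prod_vK_v$. We regard $G(F_v)$ as a subgroup of $G(\A)$. Let $B\subset G$ be the upper triangular subgroup, and let $N\subset B$ be the group of matrices
\[
n(x)=\begin{bmatrix}1&x\\0&1\end{bmatrix}.
\]
Fix a nontrivial character $\psi=\prod_v\psi_v$ of the compact group $\A/F$. Its values are $p$th roots of unity, and every character of $\A/F$ has the form $x\mapsto\psi(\lambda x)$ with $\lambda\in F$. If $\lambda\neq0$, then for all but finitely many $v$ the character $x\mapsto\psi_v(\lambda x)$ is trivial on $\OO_v$ but not on $\varpi_v^{-1}\OO_v$ (see \cite[Chapter IV]{Weil}).

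\begin{definition}
Let $g\in G(\A)$, and represent its component at $v$ by a matrix $(g_{ij})$. We set
\[
H_v(g)=\frac{\max(|g_{21}|_v,|g_{22}|_v)^2}{|\det(g_{ij})|_v},\qquad c_v(g)=\frac{g_{21}g_{22}}{\det(g_{ij})},
\]
and if $c_v(g)\neq0$ we set $e_v(g)=\ord_v(g_{21}/g_{22})\in\Z$. The \emph{height} of $g$ is $H(g)=\prod_vH_v(g)$.
\end{definition}

These quantities do not depend on the representing matrix, and they are unchanged by left multiplication by $N(\A)$. When $c_v\neq0$ they are related by
\begin{equation}\label{Hce}
H_v=|c_v|_v\,q_v^{|e_v|}.
\end{equation}
For $y\in\A^\times$ we have $H_v(a(y)g)=H_v(g)/|y_v|_v$, so by the product formula $H$ is a function on $B(F)\backslash G(\A)$. For $y,z\in\A^\times$ we also have
\begin{equation}\label{transform}
c_v\big(a(y)\,g\,a(z)\big)=c_v(g)/y_v,\qquad e_v\big(a(y)\,g\,a(z)\big)=e_v(g)+\ord_v(z_v).
\end{equation}

By the Iwasawa decomposition, $H_v(g)=1$ if and only if $g_v\in N(F_v)K_v$. More generally, the space $Y=N(F)\backslash G(\A)$ is the disjoint union of countably many compact open sets
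\[
N(F)\backslash N(\A)a(y)K=\{g\in Y: H_v(g)=|y_v|_v^{-1}\text{ for all }v\}\qquad(y\in\A^\times),
\]
which we call \emph{cells}.

The following standard count is uniform in $g$.

\begin{lemma}\label{lemmacount}
There is a constant $C_F$ such that for all $g\in G(\A)$ and $T\geq1$,
\[
\#\{\gamma\in B(F)\backslash G(F): H(\gamma g)\leq T\}\leq C_FT.
\]
\end{lemma}

\begin{proof}
The coset of $\gamma$ is determined by the line spanned by its bottom row $\xi\in F^2$. Given two distinct cosets $\gamma,\gamma'$, let
\[
d_v=\frac{|\xi g_v\wedge\xi'g_v|_v}{\|\xi g_v\|_v\,\|\xi'g_v\|_v}\leq1
\]
be the distance between the corresponding points of $\mathbb P^1(F_v)$. The product formula gives $\prod_vd_v=(H(\gamma g)H(\gamma'g))^{-1/2}$. So at any one fixed place $v$, the cosets being counted give a $1/T$-separated subset of $\mathbb P^1(F_v)$. Such a set has at most $(q_v+1)T$ elements.
\end{proof}

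We will use the prime number theorem for ray classes, a standard consequence of the Riemann hypothesis for Hecke $L$-functions of $F$ (see \cite[Chapter 9]{Rosen}). Let $S$ be a finite set of places and let $U$ be an open subgroup of $\prod_{v\in S}\OO_v^\times$. Two divisors prime to $S$ are in the same \emph{class modulo $U$} if their difference is the divisor of an element of $F^\times$ whose image in $\prod_{v\in S}F_v^\times$ lies in $U$. For $S=\varnothing$ these are the ordinary divisor classes.

\begin{theorem}\label{theoremPNT}
Each class modulo $U$ of degree $n\geq 1$ contains $q^n/(h_Un)+O_{F,S,U}(q^{n/2})$ places, where $h_U<\infty$ is the number of classes of degree zero.
\end{theorem}

In particular, if $\VV$ is large then
\begin{equation}\label{density}
\sum_{v\in\VV}q_v^{-s}\geq\theta\log\frac1{s-1}-O(1)\qquad\text{as }s\to1^+.
\end{equation}
The theorem also shows that for a character $\omega$ of $\A^\times/F^\times$ of order two, the sum of $q_v^{-s}$ over the places with $\omega(F_v^\times)=\{1\}$ is $\frac12\log\frac1{s-1}+O(1)$.

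Finally, we record the way in which invariance of a measure will be used.

\begin{lemma}\label{lemmaaverage}
Let a countable group $\Gamma$ act on a measure space $(Y,\nu)$ preserving $\nu$, and let $\Omega\subset Y$ have finite measure. Suppose that $\Gamma(g)=\{\gamma\in\Gamma:\gamma g\in\Omega\}$ is finite for almost every $g\in\Omega$. Then for every bounded measurable function $f$ on $\Omega$,
\[
\int_\Omega f\,d\nu=\int_\Omega\frac1{\#\Gamma(g)}\sum_{\gamma\in\Gamma(g)}f(\gamma g)\,d\nu(g).
\]
\end{lemma}

\begin{proof}
On the right side, take the sum over $\gamma\in\Gamma$ outside the integral and substitute $g'=\gamma g$. Since $\#\Gamma(g)=\#\Gamma(g')$, the result is
\[
\int_\Omega f(g')\,\frac{\#\{\gamma:\gamma^{-1}g'\in\Omega\}}{\#\Gamma(g')}\,d\nu(g')=\int_\Omega f\,d\nu.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{theoremrigid}}

Let $\VV$ and $\mu$ be as in the theorem. Since $G(F)$ is discrete, $\mu$ lifts to a Radon measure $\widetilde\mu$ on $G(\A)$, invariant under $G(F)$ on the left and under $a(F_v^\times)$, $v\in\VV$, on the right. It likewise lifts to Radon measures $\nu$ on $Y$ and $\nu_B$ on $B(F)\backslash G(\A)$, with the same right invariance. As $a(F^\times)$ normalizes $N(F)$, it acts on $Y$ on the left, and this action preserves $\nu$. The theorem will follow from one extra invariance.

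\begin{proposition}\label{propositioninvariant}
The measure $\widetilde\mu$ is invariant under left multiplication by $N(\A)$.
\end{proposition}

We first explain why this is enough.

\begin{proof}[Proof of Theorem \ref{theoremrigid}]
Let $G_0\subset G(\A)$ be the stabilizer of $\widetilde\mu$ under left multiplication. It is a closed subgroup containing $N(\A)$ and $G(F)$, and hence also the lower unipotent matrices. Therefore it contains the image of each $\SL_2(F_v)$, and so the image of $\SL_2(\A)$. The quotient of $G(\A)$ by this image is $\A^\times/(\A^\times)^2$. Thus $G_0$ is normal, and $Z=G_0\backslash G(\A)$ is a locally compact abelian group in which every square is trivial. The map $a$ induces a continuous surjection $\A^\times/F^\times\to Z$.

Being a closed normal subgroup of a unimodular group, $G_0$ is unimodular. So there is a unique Radon measure $\sigma$ on $Z$ such that
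\[
\int f\,d\widetilde\mu=\int_Z\int_{G_0}f(g_0g)\,dg_0\,d\sigma(G_0g)\qquad\text{for all }f\in C_c(G(\A)).
\]
By uniqueness, $\sigma$ is invariant under the images of the groups $F_v^\times$, $v\in\VV$. These images generate a dense subgroup of $Z$. Otherwise some character of $\A^\times/F^\times$ of order two would be trivial on $F_v^\times$ for all $v\in\VV$, which is impossible by \eqref{density} and the remark following it. Hence $\sigma$ is a Haar measure on $Z$, and $\widetilde\mu$ is invariant under right multiplication by all of $G(\A)$.
\end{proof}

To prove Proposition \ref{propositioninvariant} we must show that the nonconstant Fourier coefficients of $\nu$ along $N(F)\backslash N(\A)$ vanish. At a typical place $v\in\VV$ with $e_v(g)\neq0$, the orbit of $g$ under powers of $a(\varpi_v)$ meets the cell of $g$ exactly twice. The two visits are at horocyclic positions which differ by $1/c_v(g)$, so averaging over them multiplies a Fourier coefficient by $\frac12(1+\psi_v(\pm\lambda/c_v(g)))$. It is then enough to show that infinitely many of these factors differ from $1$.

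The cancellation produced by having two choices at each of many primes is the mechanism behind Hooley's theorem on roots of congruences \cite{Hoo} (see also \cite{KS}). Reducing an equidistribution problem to Fourier coefficients at the cusp is also the approach of Holowinsky \cite{Hol}. What has to be shown here is that the required primes exist for an arbitrary invariant measure.

\begin{lemma}\label{lemmainfinite}
For $\widetilde\mu$-almost every $g$, we have $c_v(g)\neq0$ for all $v\in\VV$, and $e_v(g)\neq0$ for infinitely many $v\in\VV$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemmacount}, $H_{\min}(g)=\min_{\gamma\in G(F)}H(\gamma g)$ defines a positive function on $X$. Suppose that $c_v(g)=0$ for some $v\in\VV$. Then one of $g_{21},g_{22}$ vanishes at $v$, so for one choice of sign we have $H(g\,a(\varpi_v^{\pm n}))=q_v^{-n}H(g)$ for all $n\geq0$. Thus $H_{\min}$ tends to zero along the forward or the backward orbit of $G(F)g$ under $a(\varpi_v)$. By Poincar\'e recurrence this happens only on a $\mu$-null set, which proves the first assertion.

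Suppose that the second assertion fails. Then there are a cofinite subset $\VV'\subset\VV$ and a number $T_0\geq1$ such that
\[
E=\{g\in B(F)\backslash G(\A): H(g)\leq T_0\text{ and }e_v(g)=0\text{ for all }v\in\VV'\}
\]
has positive $\nu_B$-measure. For each finitely supported vector $\mathbf n\in\Z^{\VV'}$, let
\[
E_{\mathbf n}=E\cdot\prod_va(\varpi_v^{n_v}),\qquad W(\mathbf n)=\prod_vq_v^{|n_v|}.
\]
These sets all have the same measure. By \eqref{Hce} and \eqref{transform}, on $E_{\mathbf n}$ we have $H\leq T_0W(\mathbf n)$ and $e_v=n_v$ for all $v\in\VV'$. In particular they are pairwise disjoint. Integrating Lemma \ref{lemmacount} against $\mu$ gives $\nu_B\{H\leq T\}\leq C_FT$ for $T\geq1$, and therefore
\[
\#\{\mathbf n:W(\mathbf n)\leq T\}\leq\frac{C_FT_0}{\nu_B(E)}\,T.
\]
It follows that $\sum_{\mathbf n}W(\mathbf n)^{-s}=O\big((s-1)^{-1}\big)$ as $s\to1^+$. On the other hand, \eqref{density} gives
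\[
\sum_{\mathbf n}W(\mathbf n)^{-s}=\prod_{v\in\VV'}\frac{1+q_v^{-s}}{1-q_v^{-s}}\geq\exp\Big(2\sum_{v\in\VV'}q_v^{-s}\Big)\gg(s-1)^{-2\theta}.
\]
Since $2\theta>1$, this is a contradiction.
\end{proof}

Now let $\Omega$ be a cell with $\nu(\Omega)>0$. Let $\VV_\Omega$ be the set of $v\in\VV$ such that $H_v=1$ on $\Omega$; it is cofinite in $\VV$. By \eqref{Hce}, for almost every $g\in\Omega$ and every $v\in\VV_\Omega$ we can write
\[
c_v(g)=\varpi_v^{|e_v(g)|}u_v(g),\qquad u_v(g)\in\OO_v^\times.
\]
The next lemma is in the spirit of the uniqueness theorem for the Bost--Connes system \cite{BC,Nes}. We prove it directly, since our measure is not assumed to satisfy a scaling law.

\begin{lemma}\label{lemmaunits}
With respect to the normalized restriction of $\nu$ to $\Omega$, the random variables $u_v$ \textup{(}$v\in\VV_\Omega$\textup{)} are independent and Haar distributed, and are jointly independent of the sequence $(e_v)_{v\in\VV_\Omega}$.
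\end{lemma}

\begin{proof}
Fix a finite set $S\subset\VV_\Omega$, integers $(n_v)_{v\in S}$, and a nontrivial character $\chi$ of $\prod_{v\in S}\OO_v^\times$. Let $J\geq2$ be the order of $\chi$. Define $f$ on $\Omega$ by $f=\chi((u_v)_{v\in S})$ if $e_v=n_v$ for all $v\in S$, and $f=0$ otherwise. It suffices to show that $\int_\Omega f\,d\nu=0$. For $z\in\F_q^\times$, left multiplication by $a(z^{-1})$ preserves $\Omega$ and $\nu$ and multiplies $f$ by $\chi(z)$. So we may assume that $\chi$ is trivial on $\F_q^\times$.

Let $\CC$ be a divisor class, and let $\PP$ be the set of places of $\VV$ lying in $\CC$. We consider only classes of degree so large that $\PP$ is a nonempty subset of $\VV_\Omega\setminus S$. Fix $v_0\in\PP$. For each $v\in\PP$ choose $\rho_v\in F^\times$ with divisor $v-v_0$, taking $\rho_{v_0}=1$, and put $\zeta_v=\chi(\rho_v)$. By weak approximation $\CC$ splits into $J$ classes modulo $\ker\chi$, and $\zeta_v$ determines which of these contains $v$. By Theorem \ref{theoremPNT}, each of them contains a proportion at most $1/2+o(1)$ of the places in $\CC$. Since $\theta>1/2$, there is $\eta>0$ such that for all $\CC$ of sufficiently large degree,
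\begin{equation}\label{spread}
\text{no value is taken by $\zeta_v$ for more than $(1-\eta)\#\PP$ places $v\in\PP$.}
\end{equation}
Call such classes \emph{admissible}.

Let $\CC$ be admissible, and let $\Sigma_s=\{\mathbf e\in\Z^\PP:\sum_v|e_v|=s\}$. We claim that for all $s\geq1$,
\begin{equation}\label{sphere}
\bigg|\frac1{\#\Sigma_s}\sum_{\mathbf e\in\Sigma_s}\prod_{v\in\PP}\zeta_v^{|e_v|}\bigg|\leq\kappa:=1-\eta+\eta\cos(\pi/J)<1.
\end{equation}
Choose a maximal family of disjoint pairs $\{v,w\}\subset\PP$ with $\zeta_v\neq\zeta_w$. The unpaired places all have the same $\zeta_v$, so by \eqref{spread} at least $\eta\#\PP$ places are paired. Partition $\Sigma_s$ by fixing $e_v$ for each unpaired $v$, and $|e_v|+|e_w|$ for each pair. On each part, the average factors as a product over the pairs times a number of modulus one. For a pair with $|e_v|+|e_w|=s'\geq1$ there are $4s'$ choices of $(e_v,e_w)$, and
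\[
\sum_{|e_v|+|e_w|=s'}\zeta_v^{|e_v|}\zeta_w^{|e_w|}=2(\zeta_v+\zeta_w)\sum_{i=0}^{s'-1}\zeta_v^{i}\zeta_w^{s'-1-i}
\]
has modulus at most $4s'\cos(\pi/J)$. So the average has modulus at most $\cos(\pi/J)$ on every part in which some paired coordinate is nonzero. The proportion of $\Sigma_s$ covered by these parts is at least the mean of $s^{-1}\sum_{v\text{ paired}}|e_v|$, which by symmetry is at least $\eta$. This proves \eqref{sphere}.

Let $\Gamma_\CC$ be the group of pairs $(\mathbf i,\mathbf j)\in\Z^\PP\times\Z^\PP$ with $\sum_vi_v=0$. It acts on $Y$, preserving $\nu$, by
\[
g\mapsto a\Big(\prod_{v\in\PP}\rho_v^{-i_v}\Big)\cdot g\cdot\prod_{v\in\PP}a(\varpi_v^{j_v}).
\]
The element $\prod_v\rho_v^{i_v}$ has divisor $\sum_vi_vv$. So by \eqref{transform}, this map adds $i_v$ to $\ord_vc_v$ and $j_v$ to $e_v$ for $v\in\PP$, and it does not change $H_v$ or $e_v$ for $v\notin\PP$. By \eqref{Hce}, it sends $g\in\Omega$ into $\Omega$ exactly when
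\[
|e_v(g)+j_v|=|e_v(g)|+i_v\qquad\text{for all }v\in\PP.
\]
Putting $e'_v=e_v(g)+j_v$, we see that $\Gamma_\CC(g)$ is in bijection with the set of $\mathbf e'\in\Sigma_s$, where $s=s_\CC(g):=\sum_{v\in\PP}|e_v(g)|$. The element corresponding to $\mathbf e'$ multiplies $f(g)$ by $\prod_v\zeta_v^{|e_v'|-|e_v(g)|}$.

List the admissible classes as $\CC_1,\CC_2,\ldots$, and apply Lemma \ref{lemmaaverage} to the group $\Gamma=\Gamma_{\CC_1}\times\cdots\times\Gamma_{\CC_n}$. Distinct classes involve disjoint sets of places, so $\Gamma(g)=\prod_i\Gamma_{\CC_i}(g)$. By \eqref{sphere},
\[
\Big|\int_\Omega f\,d\nu\Big|\leq\int_\Omega\kappa^{\#\{i\leq n\,:\,s_{\CC_i}(g)\geq1\}}\,d\nu(g).
\]
All but finitely many places lie in admissible classes, and each class contains finitely many places. So by Lemma \ref{lemmainfinite} the exponent tends to infinity almost everywhere as $n\to\infty$, and dominated convergence finishes the proof.
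\end{proof}

\begin{proof}[Proof of Proposition \ref{propositioninvariant}]
The compact group $\A/F$ acts on $Y$ by $g\mapsto n(x)g$, preserving each cell, and we must show that this action preserves $\nu$. A locally constant function of compact support on $Y$ is invariant under an open subgroup of $\A/F$, so it is a finite sum of eigenfunctions. It therefore suffices to show that $\int\Phi\,d\nu=0$ whenever $\Phi$ is locally constant, is supported on one cell $\Omega$ of positive measure, and satisfies
\[
\Phi(n(x)g)=\psi(\lambda x)\Phi(g)\qquad(x\in\A)
\]
for some $\lambda\in F^\times$. Such a function is invariant on the right under an open subgroup of $K$. Let $\VV'$ be the set of $v\in\VV_\Omega$ such that $\Phi$ is right $K_v$-invariant and $x\mapsto\psi_v(\lambda x)$ is trivial on $\OO_v$ but not on $\varpi_v^{-1}\OO_v$. Then $\VV'$ is cofinite in $\VV$.

Fix $v\in\VV'$ and $g\in\Omega$ with $c_v(g)\neq0$, and write $e=e_v(g)$. By \eqref{Hce} and \eqref{transform}, $g\,a(\varpi_v^j)$ lies in $\Omega$ exactly when $j\in\{0,-2e\}$. Suppose that $e\neq0$. We have $g_v\in n(x)K_v$, where we may take $x=g_{12}/g_{22}$ if $e>0$ and $x=g_{11}/g_{21}$ if $e<0$. Right multiplication by $a(\varpi_v^{-2e})$ preserves both of these ratios and reverses the sign of $e$. Since
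\[
\frac{g_{11}}{g_{21}}-\frac{g_{12}}{g_{22}}=\frac1{c_v(g)},
\]
we get $g_v\,a(\varpi_v^{-2e})\in n(\pm1/c_v(g))\,g_vK_v$, the sign being that of $e$. Hence
\[
\Phi\big(g\,a(\varpi_v^{-2e})\big)=\psi_v\big({\pm\lambda}/c_v(g)\big)\,\Phi(g).
\]
This operation does not change the components of $g$ at other places. So for any finite set $S\subset\VV'$, Lemma \ref{lemmaaverage} applied to the group generated by the elements $a(\varpi_v)$, $v\in S$, gives
\begin{equation}\label{product}
\Big|\int\Phi\,d\nu\Big|\leq\sup|\Phi|\int_\Omega\ \prod_{\substack{v\in S\\ e_v(g)\neq0}}\frac{|1+\psi_v(\lambda/c_v(g))|}{2}\,d\nu(g).
\end{equation}

Now condition on the sequence $(e_v)_{v\in\VV_\Omega}$. By Lemma \ref{lemmaunits}, the variables $1/c_v$ are then independent, and $1/c_v$ is uniformly distributed on $\varpi_v^{-|e_v|}\OO_v^\times$. If $|e_v|\geq2$ this set is a union of cosets of $\varpi_v^{-1}\OO_v$, and if $|e_v|=1$ it is $\varpi_v^{-1}\OO_v\setminus\OO_v$. In either case, for $v\in\VV'$, the event $\psi_v(\lambda/c_v)\neq1$ has probability at least $1/2$. By Lemma \ref{lemmainfinite} and the Borel--Cantelli lemma, almost surely infinitely many of these events occur. Each contributes a factor at most $\cos(\pi/p)<1$ to the product in \eqref{product}. Letting $S$ increase to $\VV'$, we obtain $\int\Phi\,d\nu=0$.
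\end{proof}

\section{Proof of Theorem \ref{theoremmultiples}}\label{sectionmultiples}

Let $m=d+1$. In this section implied constants are effective and depend only on $d$ and $R$, and $P$ is large in terms of $d$ and $R$. We write $D=D_P$, and all divisors are taken in $\NN$. A lattice in $\KK^m$ is the $R$-span of a basis, and it is unimodular if the determinant of that basis has absolute value one. We will obtain the theorem from a refinement of Minkowski's theorem.

\begin{proposition}\label{propositionlattice}
Let $\Lambda\subset\KK^m$ be a unimodular lattice and let $\beta:\Lambda\to R$ be $R$-linear. Then there are a divisor $k$ of $D$ and a nonzero $\ww\in\Lambda$ such that
\[
k\mid\beta(\ww)\qquad\text{and}\qquad\|\ww\|^m\ll\frac{\log P}{P^{1/d}}\,|k|.
\]
\end{proposition}

The link with multiples is the observation, also used in \cite[\S4]{BFS}, that an approximation to $\xx$ whose denominator is divisible by $k$ yields a better approximation to $k\xx$.

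\begin{proof}[Proof of Theorem \ref{theoremmultiples}]
We may assume that $L(\xx)>0$, so that no nonzero multiple of $\xx$ lies in $R^d$. For $Q\in\NN$, apply Proposition \ref{propositionlattice} to the lattice of vectors
\[
\ww=\big(Q^{-d}n,\ Q(n\xx-\mathbf a)\big)\qquad(n\in R,\ \mathbf a\in R^d),
\]
with $\beta(\ww)=n$. The resulting vector has norm bounded independently of $Q$, so $n\neq0$ once $|Q|$ is large. Writing $n=kn'$, we have
\[
|n'|\dist(n'k\xx,R^d)^d\leq\frac{\|\ww\|^m}{|k|}\ll\frac{\log P}{P^{1/d}}\cdot
\]
Also $\dist(n\xx,R^d)\leq\|\ww\|/|Q|\to0$ as $|Q|\to\infty$, which forces $|n'|\to\infty$. Some divisor $k$ of $D$ occurs for infinitely many $Q$, and this $k$ satisfies \eqref{smooth}.

Chebyshev's estimate $\sum_{|\ell|\leq P}\log|\ell|\ll P$ gives $\log|D|\ll P^2\log^2P$. So $|D|\leq M$ if $P$ is a small constant multiple of $\sqrt{\log M}/\log\log M$, and with this choice \eqref{smooth} implies \eqref{rate}.
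\end{proof}

To prove Proposition \ref{propositionlattice}, we measure each vector $\ww$ against the largest divisor of $D$ which divides $\beta(\ww)$, and we count the vectors which are small in this sense. A positivity inequality, averaged over the divisors of $D$, gives an upper bound which does not grow with the threshold. On the other hand, the multiples of a small vector are still fairly small, and this gives a lower bound which does grow. The divisors of $D$ play the role of the F\o lner sets in \cite{EFS}, and the weights below are an alternating sum of Chebyshev's kind.

Let $\ell_0=2$ if $R=\Z$ and $\ell_0=t$ if $R=\F_q[t]$. For $j\in R$ let
\[
\varepsilon(j)=\begin{cases}1&\text{if }\ell_0\nmid j,\\ 1-|\ell_0|&\text{if }\ell_0\mid j.\end{cases}
\]
For $\ww\in\KK^m$ and $T>0$, let
\[
\phi(\ww,T)=\prod_{i=1}^m\max\big(0,\,1-|w_i|T^{-1/m}\big)\qquad\text{if }R=\Z.
\]
If $R=\F_q[t]$, let $\phi(\ww,T)$ be $1$ when $\|\ww\|^m\leq T$ and $0$ otherwise. In both cases $0\leq\phi\leq1$, we have $\phi(\ww,T)=0$ for $\|\ww\|^m>T$, and we have $\phi(\ww,T)\geq2^{-m}$ for $\|\ww\|^m\leq2^{-m}T$.

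\begin{lemma}\label{lemmapositive}
Let $T>0$.
\begin{itemize}
\item[(i)] For every lattice $\Lambda'\subset\KK^m$ and every $R$-linear map $\beta':\Lambda'\to R$,
\[
\sum_{\ww\in\Lambda'\setminus\{0\}}\varepsilon(\beta'(\ww))\,\phi(\ww,T)\leq|\ell_0|-1.
\]
\item[(ii)] For every nonzero $\ww\in\KK^m$,
\[
\sum_{j\in\NN}\varepsilon(j)\,\phi(\ww,T/|j|)\geq\tfrac12\phi(\ww,T).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) says that the sum over all of $\Lambda'$, including $\ww=0$, is at most zero.

Suppose that $R=\Z$, so that $\varepsilon(j)=-(-1)^j$. Let $I$ be a cube of volume $T$ with sides parallel to the axes. Then $T\phi(\ww,T)=\vol(I\cap(I-\ww))$, and so
\[
T\sum_{\ww\in\Lambda'}(-1)^{\beta'(\ww)}\phi(\ww,T)=\int_{\R^m/\Lambda'}\Big(\sum_{\ww\in\Lambda'}(-1)^{\beta'(\ww)}\mathbf 1_I(\mathbf y+\ww)\Big)^2d\mathbf y\geq0.
\]
This is (i). For (ii), the function $f(j)=\phi(\ww,T/j)$ is a product of nonnegative, nonincreasing, convex functions of $j>0$. It therefore has the same three properties, and it vanishes for large $j$. The differences $f(j)-f(j+1)$ are thus nonincreasing and sum to $f(1)$ over $j\geq1$. Their sum over odd $j$ is at least $f(1)/2$, as required.

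Suppose that $R=\F_q[t]$. The vectors $\ww\in\Lambda'$ with $\|\ww\|^m\leq T$ form a finite group, in which those with $t\mid\beta'(\ww)$ form a subgroup of index at most $q$. This is (i). For each $n\geq1$ the sum of $\varepsilon(j)$ over monic $j$ of degree $n$ is $q^n-q\cdot q^{n-1}=0$, so the sum in (ii) equals $\phi(\ww,T)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propositionlattice}]
For $k\mid D$ let $\Lambda_k=\{\ww\in\Lambda:k\mid\beta(\ww)\}$, a sublattice of index at most $|k|$. For nonzero $\ww\in\Lambda$ let
\[
\Delta(\ww)=\gcd(\beta(\ww),D),\qquad h(\ww)=\frac{\|\ww\|^m}{|\Delta(\ww)|},
\]
and let $\delta>0$ be the minimum of $h$. We must show that $\delta\ll P^{-1/d}\log P$. Put $T=\delta P$. We may assume that $T\geq2^m$, since otherwise we are done. Let $\tau$ be the number of divisors of $D$, and let
\[
\mathcal W=\{\ww\in\Lambda\setminus\{0\}:h(\ww)\leq2^{-m}T\}.
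\]
We will bound $\#\mathcal W$ from above and from below.

\smallskip
\emph{The upper bound.} Apply Lemma \ref{lemmapositive}(i) to $\Lambda_k$ and $\beta/k$, with $T|k|$ in place of $T$, and sum over $k\mid D$. The divisors $k$ with $\ww\in\Lambda_k$ are those of the form $\Delta(\ww)/j$, so we get
\[
S_1:=\sum_{\ww\neq0}\ \sum_{j\mid\Delta(\ww)}\varepsilon\Big(\frac{j\beta(\ww)}{\Delta(\ww)}\Big)\,\phi\Big(\ww,\frac{T|\Delta(\ww)|}{|j|}\Big)\leq(|\ell_0|-1)\tau.
\]
By Lemma \ref{lemmapositive}(ii),
\[
S_2:=\sum_{\ww\neq0}\ \sum_{j\in\NN}\varepsilon(j)\,\phi\Big(\ww,\frac{T|\Delta(\ww)|}{|j|}\Big)\geq2^{-m-1}\#\mathcal W.
\]
In both sums a nonzero term has $|j|h(\ww)\leq T$, and hence $|j|\leq P$. If $j\mid\Delta(\ww)$ and $\ell_0^r\nmid\Delta(\ww)$, then $\ell_0$ does not divide $\beta(\ww)/\Delta(\ww)$, and the pair $(\ww,j)$ contributes equally to $S_1$ and $S_2$.

We count the remaining pairs. Fix $j$ with $|j|\leq P$. It has at most $\log_2P$ prime factors counted with multiplicity, and all of them divide $D$. So the number of divisors $\Delta$ of $D$ such that $j\nmid\Delta$ or $\ell_0^r\mid\Delta$ is at most $\tau(1+\log_2P)/(r+1)$. Fix such a $\Delta$. The vectors with $\Delta(\ww)=\Delta$ and $|j|h(\ww)\leq T$ lie in $\Lambda_\Delta$ and satisfy $\|\ww\|^m\leq T|\Delta|/|j|$. Every nonzero vector of $\Lambda_\Delta$ satisfies $\|\ww\|^m\geq\delta|\Delta|$, so by comparing volumes there are $O(P/|j|)$ such vectors. Consequently
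\[
|S_1-S_2|\ll\frac{\tau\log P}{r}\sum_{|j|\leq P}\frac P{|j|}\ll\frac{\tau P\log^2P}{r}\leq\tau,
\]
and therefore
\begin{equation}\label{upper}
\#\mathcal W\ll\tau.
\end{equation}

\smallskip
\emph{The lower bound.} Call a divisor $k$ of $D$ \emph{interior} if every prime occurs in $k$ with exponent at most $r-2\log_2P$. In that case $kij\mid D$ for all $i,j\in\NN$ with $|i|,|j|\leq P$. The proportion of divisors which are not interior is $O(P\log P/r)$, so at least $\tau/2$ divisors are interior.

Let $k$ be interior. By Minkowski's theorem, or its analogue for Laurent series \cite{Mah}, there is a nonzero $\ww\in\Lambda_k$ with $\|\ww\|^m\leq|k|$. Write $\ww=i\uu$, where $i\in\NN$ and $\uu$ is primitive in $\Lambda$. Then $k$ divides $\Delta(\ww)$, which divides $i\Delta(\uu)$, so $kj=i\Delta(\uu)$ for some $j\in\NN$. The inequality $\|\ww\|^m\leq|k|$ now reads
\[
|i|^d\,|j|\,h(\uu)\leq1.
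\]
In particular $h(\uu)\leq1$ and $|i||j|\leq1/h(\uu)\leq1/\delta\leq P$. Let $\mathcal U$ be the set of primitive vectors $\uu$ which arise in this way from interior divisors. The triple $(\uu,i,j)$ determines $k$, and for each $\uu$ there are $O(\log P/h(\uu))$ possible pairs $(i,j)$. Thus
\begin{equation}\label{cover}
\tau\ll\log P\sum_{\uu\in\mathcal U}\frac1{h(\uu)}\cdot
\end{equation}

Fix $\uu\in\mathcal U$, with $k$ and $j$ as above, and let $i'\in\NN$ satisfy $|i'|^d\leq2^{-m}T/h(\uu)$. The right side lies between $1$ and $P$. So there are $\gg(T/h(\uu))^{1/d}$ choices of $i'$, and each has $|i'|\leq P$. Since $\Delta(\uu)\mid kj$ and $k$ is interior, we have $i'\Delta(\uu)\mid D$. It follows that $\Delta(i'\uu)=i'\Delta(\uu)$ and $h(i'\uu)=|i'|^dh(\uu)$, so that $i'\uu\in\mathcal W$. Different pairs $(i',\uu)$ give different vectors. Using $h\geq\delta$ and \eqref{cover}, we find
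\[
\#\mathcal W\gg\sum_{\uu\in\mathcal U}\Big(\frac T{h(\uu)}\Big)^{1/d}\geq T^{1/d}\delta^{1-1/d}\sum_{\uu\in\mathcal U}\frac1{h(\uu)}\gg\frac{\delta P^{1/d}}{\log P}\,\tau.
\]
Comparing with \eqref{upper} gives $\delta\ll P^{-1/d}\log P$.
\end{proof}

\end{document}
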